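\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\calclayout

\def\AA{\mathord{\mathbf{A}}}
\def\CC{\mathord{\mathbf{C}}}
\def\DD{\mathord{\mathbf{D}}}
\def\FF{\mathord{\mathbf{F}}}
\def\PP{\mathord{\mathbf{P}}}
\def\QQ{\mathord{\mathbf{Q}}}
\def\RR{\mathord{\mathbf{R}}}
\def\ZZ{\mathord{\mathbf{Z}}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
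\newtheorem{ex}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Higher Ramanujan equations at $p$-adic points]{Higher Ramanujan equations at $p$-adic points:\\ Hankel determinants and large transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi_g$ be Fonseca's solution of the higher Ramanujan equations, evaluated at a $p$-adic period matrix $q$. We prove lower bounds, growing linearly with $g$, for the transcendence degree of its values. If $q_1,\ldots,q_n$ are pairwise multiplicatively independent points of the punctured open unit disc of $\CC_p$ lying in a multiplicative group of rank two, then at least $n$ of the $3n$ numbers $E_2(q_j)$, $E_4(q_j)$, $E_6(q_j)$ are algebraically independent. If $q$ is the period matrix of a simple abelian variety of dimension $g$, if either $q$ or this variety is defined over $\overline{\QQ}$, and if $q'$ is obtained by deleting the last row and column of $q$, then $\varphi_g(q)$ and $\varphi_{g-1}(q')$ generate a field of transcendence degree at least $2g-1$. Both results come from one estimate for Hankel matrices of derivatives of theta functions.
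\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $B_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a symplectic-Hodge basis of their de Rham cohomology \cite{fonseca16}. In \cite{fonseca17}, Fonseca constructs a holomorphic map $\varphi_g$ from the Siegel upper half-space to $B_g(\CC)$ which solves a system of algebraic differential equations, the \emph{higher Ramanujan equations}. For $g=1$ it is the triple $(E_2,E_4,E_6)$, where
\[
E_2=1-24\sum_{n\ge1}\frac{nq^n}{1-q^n},\quad
E_4=1+240\sum_{n\ge1}\frac{n^3q^n}{1-q^n},\quad
E_6=1-504\sum_{n\ge1}\frac{n^5q^n}{1-q^n}.
\]
He relates the values of $\varphi_g$ to periods of abelian varieties, and asks whether the method behind Nesterenko's theorem \cite{nesterenko96},
\begin{equation}\label{nest}
\trdeg_{\QQ}\QQ(q,E_2(q),E_4(q),E_6(q))\ge 3\qquad(0<|q|<1),
\end{equation}
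can be carried over to higher dimension. The hope is to obtain many algebraically independent numbers when $g$ is large.

The inequality (\ref{nest}) holds both for $q\in\CC$ and for $q\in\CC_p$ (cf. \cite{waldschmidt97}). Likewise, $\varphi_g$ can be written in terms of theta series in the variables $q_{kl}=e^{2\pi i\tau_{kl}}$, and these series converge on the set $\DD_g$ of symmetric $g\times g$ matrices $q$ with entries in $\CC_p^\times$ for which $(-\log|q_{kl}|)$ is positive-definite. Each $q\in\DD_g$ thus gives a point $\varphi_g(q)\in B_g(\CC_p)$, lying over the totally degenerate abelian variety $X_q$ with period matrix $q$. This paper is about these $p$-adic values.

\subsection{}
The problem is already open for diagonal matrices, where it concerns classical Eisenstein series at several points. The following is the $p$-adic form of a conjecture of Bertrand \cite{bertrand97}.

\begin{conj}
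Let $q_1,\ldots,q_n\in\CC_p$ be pairwise multiplicatively independent algebraic numbers with $0<|q_j|<1$. Then the $3n$ numbers $E_2(q_j)$, $E_4(q_j)$, $E_6(q_j)$ are algebraically independent.
\end{conj}

For complex periods, a general algebraic independence theorem was announced in December 2026 \cite{openai26}. We know it through the accounts in \cite{wang26} and \cite{xiang26}, where the statements concern the complex comparison isomorphism, and we make no use of it. Over $\CC_p$, the main results are the transcendence theorems of \cite{bertrand76} and \cite{BDGP96}, and (\ref{nest}). We know of no result in the literature giving more than three algebraically independent $p$-adic values of elliptic or Siegel quasimodular forms at algebraic points, whatever the genus and the number of points.

\subsection{}
We shall prove bounds that grow linearly. Let $q_1,\ldots,q_n\in\CC_p$, with $0<|q_j|<1$, be pairwise multiplicatively independent elements of a multiplicative group of rank two. They need not be algebraic. Then (Corollary \ref{eisenstein})
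\begin{equation}\label{introA}
\trdeg_{\QQ}\QQ\big(E_2(q_j),E_4(q_j),E_6(q_j)\ ;\ 1\le j\le n\big)\ge n.
\end{equation}
For instance, this applies to the $2$-adic values at $q_j=2\cdot3^j$. More generally, we have $\trdeg_{\QQ}\QQ(\varphi_g(q))\ge g$ whenever the entries of $q\in\DD_g$ generate a group of rank two and $X_q$ has no repeated isogeny factor (Theorem \ref{ranktwo}).

Our second application assumes no multiplicative relation. Let $q\in\DD_g$ be such that $X_q$ is simple, and let $q'\in\DD_{g-1}$ be obtained by deleting its last row and column. If the entries of $q$ are algebraic, or if $X_q$ is definable over $\overline{\QQ}$, then (Theorem \ref{minor})
\begin{equation}\label{introB}
\trdeg_{\QQ}\QQ(\varphi_g(q),\varphi_{g-1}(q'))\ge 2g-1.
\end{equation}

The general principle is Theorem \ref{main}. Regard $q$ as a pairing $\ZZ^g\times\ZZ^g\to\CC_p^\times$, and suppose that $\ZZ^g$ contains two mutually orthogonal sublattices, of nearly equal ranks, whose sum has corank $c\ge1$. Under a nondegeneracy condition and a Diophantine condition, the transcendence degree of $\QQ(\varphi_g(q))$ is at least $g/c$. The Diophantine condition holds automatically if $q$ is algebraic, or if its entries generate a group of rank two.

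These bounds are not expected to be optimal. For algebraic points, (\ref{introA}) is one third of what the conjecture predicts, and the conjecture itself remains open.

\subsection{}
Let us illustrate the method with $g=3$ and $q_{13}=1$. Write $\theta_q$ for the theta series of $q$. For $z=(z_1,z_2,0)$ and $z'=(0,z_2',z_3')$, we have
\[
\theta_q(e^{z+z'})=\sum_{k\in\ZZ}q_{22}^{k^2/2}\Big(e^{kz_2}\theta_{q_{11}}(q_{12}^ke^{z_1})\Big)\Big(e^{kz'_2}\theta_{q_{33}}(q_{23}^ke^{z'_3})\Big).
\]
Each term is the product of a function of $z$ and a function of $z'$, and its valuation is $\gg k^2$. Consider the Hankel matrix of the derivatives $\partial_z^\alpha\partial_{z'}^\beta$ of this function at the origin, up to orders comparable to $N$. It has about $N^2$ columns, and a zero estimate shows that they are linearly independent. By the formula above, the matrix loses half of its rank modulo $p^U$, for some $U\gg N^4$. On the other hand, its entries are polynomials of degree $O(N)$ and logarithmic height $O(N\log N)$ in finitely many numbers algebraic over $\QQ(\varphi_3(q))$. If $t$ is the transcendence degree of this field, the arithmetic B\'ezout inequality yields $U\ll N^{t+1}\log N$. Hence $t\ge3$.

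\subsection{}
Unlike Nesterenko, we construct no auxiliary function at the cusp, but several of our tools are borrowed. Chudnovsky's proof that two of $E_2(q),E_4(q),E_6(q)$ are algebraically independent already exploits functions on an infinite cyclic covering of an elliptic curve \cite{chudnovsky84}. Hankel determinants were applied to the arithmetic of partial theta series by B\'ezivin \cite{bezivin98}. The idea that an interpolation determinant is small \emph{with multiplicity}, and that this can be fed into a criterion for algebraic independence, is due to Laurent and Roy \cite{LR99}, \cite{LR01}. Theorem \ref{criterion} is a $p$-adic criterion of their kind, proved by successive intersections as in Philippon \cite{philippon86a}. The zero estimate of Section \ref{seczero} follows Philippon's argument in \cite{philippon86b}. We prove both in the form needed here.

\subsection{Terminology and notations}

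\subsubsection{}
We fix a prime $p$. The valuation $v$ of $\CC_p$ is normalized by $v(p)=1$, and $\OO$ is its valuation ring. The valuation of a tuple is the minimum of the valuations of its entries, and congruences are taken in $\OO$.

\subsubsection{}
If $x$ is a $\CC_p$-point of a variety over $\QQ$, then $\QQ(x)\subset\CC_p$ denotes its residue field. The \emph{length} of a polynomial over $\ZZ$ is the sum of the ordinary absolute values of its coefficients.

\subsubsection{}\label{normend}
Let $X$ be an abelian variety over $\CC$ or $\CC_p$, and $\Theta$ be a divisor defining a principal polarization. The \emph{degree} of an abelian subvariety $Y$ is $\deg Y=\Theta^{\dim Y}\cdot Y$. We denote by $Y^\perp$ the complementary abelian subvariety. Over $\CC$, its Lie algebra is the orthogonal complement of $\Lie Y$ for the Hermitian form of the polarization. There are an integer $1\le d\le\deg Y$ and an endomorphism $\varepsilon$ of $X$, fixed by the Rosati involution, such that $\varepsilon^2=d\varepsilon$, $\varepsilon(X)=Y$, and $(d-\varepsilon)(X)=Y^\perp$ (\cite{BL04} 5.3).

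\section{The solution $\varphi_g$ at $p$-adic points}

In this section we define $\varphi_g(q)$ for $q\in\DD_g$ and we state the main theorem.

\subsection{Totally degenerate abelian varieties}\label{degenerate}

Let $q\in\DD_g$, and fix square roots of its diagonal entries. For $m,n\in\ZZ^g$, put
\[
q(m,n)=\prod_{k,l}q_{kl}^{m_kn_l},\qquad Q(n)=\prod_kq_{kk}^{n_k^2/2}\prod_{k<l}q_{kl}^{n_kn_l}.
\]
Then $Q(m+n)=Q(m)Q(n)q(m,n)$, and $v\circ Q$ is a positive-definite quadratic form. Let $q^m$ be the point of the torus $(\CC_p^\times)^g$ at which the character $u^n$ takes the value $q(m,n)$. The series $\theta(u)=\theta_q(u)=\sum_nQ(n)u^n$ converges on the torus and satisfies
\begin{equation}\label{funceq}
\theta(u^{-1})=\theta(u),\qquad \theta(q^mu)=Q(m)^{-1}u^{-m}\theta(u).
\end{equation}
Note that $\theta(1)$ is a unit of $\OO$.

We shall use the following standard facts (\cite{mumford72}, \cite{gerritzen70}, \cite{FvdP04} Chapter 6). The quotient $X_q=(\CC_p^\times)^g/q^{\ZZ^g}$ is an abelian variety, and the divisor $\Theta_q$ of $\theta$ defines a principal polarization on it. Every endomorphism of $X_q$ lifts to the torus. In terms of their action on characters, the endomorphisms are the integral matrices $M$ for which there is an integral matrix $M'$ with
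\[
q(m,Mn)=q(M'm,n)\qquad(m,n\in\ZZ^g),
\]
and the Rosati involution exchanges $M$ and $M'$.

Put $\partial_k=u_k\,\partial/\partial u_k$. We identify $\delta=\sum_k a_k\partial_k\in\Lie X_q$ with the linear form $n\mapsto\sum_k a_kn_k$, so that $\delta u^n=\delta(n)u^n$. An endomorphism $M$ acts on $\Lie X_q$ by $\delta\mapsto\delta\circ M$.

\begin{defi}
Two subspaces $V,V'$ of $\QQ^g$ are \emph{$q$-orthogonal} if $q(m,n)$ is a root of unity for all $m\in V\cap\ZZ^g$ and $n\in V'\cap\ZZ^g$. A \emph{splitting} of $q$ is an ordered pair $(E,E')$ of nonzero $q$-orthogonal subspaces with $\QQ^g=E\oplus E'$.
\end{defi}

By positivity, $q$-orthogonal subspaces meet trivially. They are spanned by subgroups $\Lambda,\Lambda'$ of $\ZZ^g$ with $q(\Lambda,\Lambda')=1$. For a splitting, a suitable multiple of the projector onto $E$ along $E'$ defines an endomorphism of $X_q$. In particular, there is no splitting if $X_q$ is simple.

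\subsection{Formal theta functions}

Let $X$ be an abelian variety over $\CC$ or $\CC_p$, and $\Theta$ be an effective divisor defining a principal polarization, with $0\notin\Theta$. Let $\partial_1,\ldots,\partial_g$ be a basis of $\Lie X$, and $\omega_1,\ldots,\omega_g$ be the dual basis. We expand functions at the origin in the formal coordinates $z_k$ given by $dz_k=\omega_k$.

\begin{defi}
A \emph{formal theta function} for $(X,\Theta)$ is an invertible power series $\sigma(z)$ such that each $-\partial_k\partial_l\log\sigma$ is the expansion of a rational function $\wp_{kl}$ on $X$, and $\wp_{kl}+\partial_k\partial_l\log f$ is regular wherever $f$ is a local equation of $\Theta$.
\end{defi}

The form $\sum_l\wp_{kl}\omega_l$ is then closed, and it becomes regular locally after adding $d(\partial_kf/f)$. It thus has a class $\eta_k\in H^1_{\rm dR}(X)$. These notions are algebraic, so they can be transported by a field isomorphism $\CC_p\cong\CC$.

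\begin{lemma}\label{complextheta}
Let $X=V/\Omega$ be complex, and let $\mathsf{h}$ be the Hermitian form of $\Theta$, antilinear in the first variable. Every formal theta function $\sigma$ is an entire function on $V$ with divisor $\Theta$, and
\begin{equation}\label{automorphy}
\sigma(z+\gamma)=e^{\ell_\gamma(z)+c_\gamma}\sigma(z),\qquad \ell_\gamma(z)=\pi\mathsf{h}(\gamma,z)+\mathsf{s}(\gamma,z)\qquad(\gamma\in\Omega),
\end{equation}
for some constants $c_\gamma$ and some symmetric $\CC$-bilinear form $\mathsf{s}$. Moreover, $(\omega_1,\ldots,\omega_g,\eta_1,\ldots,\eta_g)$ is a symplectic-Hodge basis.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the canonical theta function with divisor $\Theta$ (\cite{BL04} 3.2). The function $\wp_{kl}+\partial_k\partial_l\log\vartheta$ is holomorphic on $X$, hence constant. Thus $\sigma/\vartheta$ is the exponential of a polynomial of degree at most two, which gives (\ref{automorphy}).

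Write $X=\CC^g/(\ZZ^g+\tau\ZZ^g)$. Suppose first that $\sigma$ is a translate of Riemann's theta function, and that $\omega_k$ is $2\pi i$ times the differential of the $k$th coordinate. Then $\eta_k=-[d(\partial_k\log\sigma)]$ has period $0$ on $\ZZ^g$, and period $\delta_{kl}$ on the $l$th column of $\tau$. By \cite{fonseca17} Theorem 4.2 and Corollary 4.4, $(\omega,\eta)$ is the symplectic-Hodge basis defining $\varphi_g(\tau)$. A change of basis of $\Lie X$ transforms $\omega$ and $\eta$ contragrediently, and a change of $\sigma$ adds a constant symmetric matrix to $(\wp_{kl})$. Both operations preserve symplectic-Hodge bases.
\end{proof}

\subsection{Definition of $\varphi_g(q)$ and statement of the main theorem}

Let $q\in\DD_g$. By (\ref{funceq}), the series
\begin{equation}\label{defsigma}
\sigma(z)=\theta(e^{z_1},\ldots,e^{z_g})/\theta(1)
\end{equation}
is an even formal theta function for $(X_q,\Theta_q)$. We let $\varphi_g(q)\in B_g(\CC_p)$ be the point given by $X_q$, its principal polarization, and the basis
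\[
\omega_k=du_k/u_k,\qquad \eta_k=-[d(\partial_k\log\theta)].
\]
As we have just seen, the same formulas define $\varphi_g(\tau)$ when $q_{kl}=e^{2\pi i\tau_{kl}}$. Another choice of square roots translates $\theta$ and leaves $\varphi_g(q)$ unchanged.

\begin{defi}
Let $\Gamma\subset\CC_p^\times$ be the group generated by the entries of $q$. We say that $q$ is \emph{Diophantine} if, for every $\epsilon>0$ and every sufficiently large $B$, each monomial $x\ne1$ in the $q_{kl}$ with exponents in $[-B,B]$ satisfies $v(x-1)\le B^\epsilon$. This condition depends only on $\Gamma$.
\end{defi}

\begin{lemma}\label{dioph}
If $\Gamma\subset\overline{\QQ}^\times$, or if $\Gamma$ has rank at most two, then $q$ is Diophantine.
\end{lemma}

\begin{proof}
In both cases we even have $v(x-1)=O(\log B)$. In the first case, this is the lower bound for $p$-adic linear forms in logarithms \cite{yu07}. In the second, $v$ is nontrivial on $\Gamma$, so the torsion-free group $\Gamma\cap(1+p^2\OO)$ is trivial or generated by one element $x_0$. If $v(x-1)\ge2$, then $x=x_0^b$ for a nonzero integer $b=O(B)$, and $v(x-1)=v(x_0-1)+v(b)$.
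\end{proof}

\begin{theorem}\label{main}
Let $q\in\DD_g$ be Diophantine, and let $V_1,V_2$ be $q$-orthogonal subspaces of $\QQ^g$ whose dimensions $d_1,d_2$ satisfy
\begin{equation}\label{dims}
d_1-d_2\in\{0,1\},\qquad c:=g-d_1-d_2\ge1.
\end{equation}
Assume that every splitting $(E,E')$ of $q$ satisfies
\begin{equation}\label{stable}
\dim(V_1\cap E)+\dim(V_2\cap E')<d_1.
\end{equation}
Then
\[
\trdeg_{\QQ}\QQ(\varphi_g(q))\ge g/c.
\]
\end{theorem}

The proof occupies Sections \ref{seccrit} to \ref{sechankel}.

\subsection{Products and the case $g=1$}\label{genusone}

The theta series of a block diagonal matrix $q\oplus q'$, whose entries outside the two blocks are $1$, is the product of those of $q$ and $q'$. Hence $\varphi_{g+g'}(q\oplus q')$ classifies the product of the objects classified by $\varphi_g(q)$ and $\varphi_{g'}(q')$, and
\begin{equation}\label{product}
\QQ(\varphi_{g+g'}(q\oplus q'))\subset\QQ(\varphi_g(q),\varphi_{g'}(q')).
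\end{equation}

For $g=1$, the Tate curve $X_q$ has the equation $y^2=4x^3-\frac{E_4(q)}{12}x+\frac{E_6(q)}{216}$, where
\[
x(u)=\frac{E_2(q)}{12}+\sum_{n\in\ZZ}\frac{q^nu}{(1-q^nu)^2},\qquad \frac{dx}{y}=\frac{du}{u}.
\]
Jacobi's triple product gives $\wp_{11}(u)=x(-q^{1/2}u)-E_2(q)/12$. Since translations act trivially on cohomology, $\eta_1$ is the class of $(x-E_2(q)/12)\,dx/y$. Therefore
\begin{equation}\label{eisfield}
\QQ(\varphi_1(q))\subset\QQ(E_2(q),E_4(q),E_6(q)).
\end{equation}

\section{A $p$-adic criterion with multiplicities}\label{seccrit}

Let $\xi\in\OO^r$, let $Z\subset\AA^r_{\QQ}$ be its Zariski closure, and put $t=\dim Z=\trdeg_{\QQ}\QQ(\xi)$. In this section we prove the following inequality.

\begin{theorem}\label{criterion}
There is a constant $C$, depending only on $\xi$, with the following property. Let $m$, $U$, and $S\le D\le A$ be positive integers. Let $\mathcal{F}$ be a finite family of polynomials in $\ZZ[x_1,\ldots,x_r]$, of degree at most $D$, the sum of whose lengths is at most $e^A$. Assume that
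\begin{enumerate}
\item every $F\in\mathcal{F}$ lies in the ideal $(x_1-\xi_1,\ldots,x_r-\xi_r,p^U)^S$ of $\OO[x]$;
\item the members of $\mathcal{F}$ have no common zero $y\in Z(\CC_p)$ with $y\equiv\xi\bmod p^m$.
\end{enumerate}
Then
\[
U\le C\Big(\frac DS\Big)^t\Big(\frac AS+m\Big).
\]
\end{theorem}

\subsection{Heights and multiplicities of cycles}

Let $h$ be the height of cycles on $\PP^r_{\ZZ}$ attached to $\OO(1)$ with its Fubini--Study metric (\cite{faltings91} \S2, \cite{BGS94} \S3). It is additive, and nonnegative on effective cycles. A subvariety of $\PP^r_{\FF_p}$ of degree $d$ has height $d\log p$. For a horizontal cycle $Y$, we write $\deg Y$ for the degree of its generic fiber. If $Y$ is horizontal and effective, and if $F$ is an integral form of degree $D$ and length at most $e^A$ vanishing on no component of $Y$, then
\begin{equation}\label{bezout}
h(Y\cdot\ddiv F)\le D\,h(Y)+A\deg Y.
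\end{equation}

Fix $m$ and $U$. Choose a complete discretely valued subfield $K$ of $\CC_p$ with residue field $\overline{\FF}_p$, and a point $a\in\OO_K^r$ congruent to $\xi$ modulo $p^{\max(m,U)}$. Let $e_K$ be the absolute ramification index of $K$. Let $\overline a$ be the closed point of $\AA^r_{\OO_K}\subset\PP^r_{\OO_K}$ to which $a$ reduces, and put
\[
\mathfrak a=(x_1-a_1,\ldots,x_r-a_r,p^U)\subset\OO_K[x].
\]
A polynomial lies in $\mathfrak a^S$ if and only if its Taylor coefficient at $a$ of index $\alpha$ has valuation at least $U(S-|\alpha|)$, for every $\alpha$. The same holds over $\OO$. Hence condition (1) means that $\mathcal{F}\subset\mathfrak a^S$.

For an integral closed subscheme $Y$ of $\PP^r_{\OO_K}$ containing $\overline a$, let $\mult(Y)$ be the Hilbert--Samuel multiplicity of $\mathfrak a$ in $\OO_{Y,\overline a}$, divided by $e_K$. Put $\mult(Y)=0$ if $\overline a\notin Y$. We extend $\mult$ to cycles by linearity, and to cycles on $\PP^r_{\ZZ}$ by flat pullback. For instance,
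\begin{equation}\label{multP}
\mult(\PP^r_{\ZZ})=U.
\end{equation}

\begin{lemma}\label{multlemma}
Let $Y$ be an integral closed subscheme of $\PP^r_{\ZZ}$.
\begin{enumerate}
\item If $\dim Y\ge1$, and $F$ is a homogenization of an element of $\mathfrak a^S\cap\ZZ[x]$ which does not vanish on $Y$, then $\mult(Y\cdot\ddiv F)\ge S\mult(Y)$.
\item If $Y$ is vertical, then $\mult(Y)\le h(Y)/\log p$.
\item If $Y$ is horizontal and has no point in the ball $\xi+p^m\OO^r$, then $\mult(Y)\le m\deg Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The analog of (1) for subschemes and polynomials over $\OO_K$ follows from \cite{matsumura86} Theorems 14.7 and 14.9. It implies (1), because flat pullback commutes with intersection by a Cartier divisor.

In (2), we may assume that $Y$ lies over $p$. Its pullback is $e_K$ times the cycle of $Y\otimes\overline{\FF}_p$, on which $\mathfrak a$ generates the maximal ideal of $\overline a$. The claim follows, since the multiplicity of a point on a projective variety is at most its degree.

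For (3), pull $Y$ back to $\OO_K$. As long as the cycle has dimension at least two, the components of its special fiber have positive dimension. We can then find a hyperplane $\sum_i b_i(x_i-a_i)=0$, with $b_i\in\OO_K$, containing none of them. Intersecting with it gives a horizontal cycle of the same degree and, by the analog of (1), does not decrease $\mult$. We finally reach a sum of closures of closed points $y$ of $Y_K$. If such a closure contains $\overline a$, its multiplicity can be computed on its normalization, and equals $[K(y):K]\min(U,v(y-a))$. By hypothesis $v(y-a)<m$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

The implied constants below depend only on $\xi$. Put $s=r-t$. Since $\xi$ lies over the generic point of $Z$, there are $F_1,\ldots,F_s\in\ZZ[x]$ which, on a Zariski neighborhood of $\xi$, define $Z$ and have independent differentials. We fix them once and for all. After adding a constant to $m$, we may assume that this neighborhood contains the ball $\mathcal{B}=\xi+p^m\OO^r$. Choose $K$ and $a$ as above, and note that $F_1,\ldots,F_s\in\mathfrak a$.

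Starting from $Y_0=\PP^r_{\ZZ}$, we construct effective horizontal cycles $Y_i$ of dimension $r+1-i$, each of whose components has a point in $\mathcal{B}$. Suppose that $1\le i\le r+1$ and that $Y_{i-1}$ is given.

If $i\le s$, then $F_i$ vanishes on no component of $Y_{i-1}$, by the independence of the differentials on $\mathcal{B}$. If $i>s$, each component of $Y_{i-1}$ has a point in $Z(\CC_p)\cap\mathcal{B}$, at which some member of $\mathcal{F}$ is nonzero. There are at most $\deg Y_{i-1}$ components. Hence some linear combination $F_i$ of the members of $\mathcal{F}$, with integer coefficients in $[0,\deg Y_{i-1}]$, vanishes on none of them. We homogenize it to degree $D$.

In both cases, write
\[
Y_{i-1}\cdot\ddiv F_i=Y_i+Y_i'+Y_i'',
\]
where $Y_i''$ is the vertical part, and $Y_i'$ collects the horizontal components with no point in $\mathcal{B}$. For dimension reasons, $Y_{r+1}=Y_{r+1}'=0$.

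For $i\le s$, the degrees and heights of these cycles are $O(1)$. For $i=s+j$ with $1\le j\le t+1$, we have $\deg(Y_i+Y_i')=O(D^j)$. As $D\le A$, the logarithm of the length of $F_i$ is then $O(A)$, and (\ref{bezout}) gives by induction
\[
h(Y_i+Y_i'+Y_i'')=O(D^{j-1}A).
\]
Put $S_i=1$ for $i\le s$, and $S_i=S$ for $i>s$. By Lemma \ref{multlemma},
\[
S_i\mult(Y_{i-1})\le\mult(Y_i)+m\deg Y_i'+h(Y_i'')/\log p.
\]
Combining these inequalities with (\ref{multP}), we obtain
\[
U\ll m\sum_{j=0}^t\frac{D^j}{S^j}+\sum_{j=1}^{t+1}\frac{D^{j-1}A}{S^j}.
\]
Since $S\le D$, this proves the theorem. \qed

\section{A zero estimate for derivatives of theta functions}\label{seczero}

Let $\sigma$ be a formal theta function for $(X,\Theta)$, where $X$ has dimension $g$ over $\CC$ or $\CC_p$. Let $W_1,W_2$ be subspaces of $\Lie X$ whose dimensions satisfy $w_2\ge1$ and $w_1-w_2\in\{0,1\}$.

\begin{defi}
The pair $(W_1,W_2)$ is \emph{nondegenerate up to degree $\Delta$} if every abelian subvariety $Y\ne0,X$ of degree at most $\Delta$ satisfies
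\[
\dim(W_1\cap\Lie Y)+\dim(W_2\cap\Lie Y^\perp)<w_1.
\]
\end{defi}

We regard the elements of $\Sym^{\le N}W_i$ as differential operators of order at most $N$, and we put $\kappa=9^g(2g)!$. The goal of this section is the following estimate.

\begin{theorem}\label{zero}
Let $N,L\ge1$ be integers with $L^gN^{w_2}\le N^{w_1}$. Assume that $(W_1,W_2)$ is nondegenerate up to degree $\kappa N^g$. Let $\sum_jP_j\otimes f_j$ be a nonzero element of $\Sym^{\le N}W_2\otimes H^0(X,\OO_X(3L\Theta))$. Then some derivative of
\[
\sum_jP_j(f_j\sigma^{3L})
\]
along $W_1$, of order at most $4g^2\kappa N$, is nonzero at the origin.
\end{theorem}

We may work over $\CC$, with the notations of Lemma \ref{complextheta}.

\subsection{A vector extension of $X$}

Consider the commutative group
\[
G=(V\times W_2^\vee)/\{(\gamma,-\ell_\gamma|_{W_2})\mid\gamma\in\Omega\},
\]
an extension of $X$ by $W_2^\vee$. We write $x=(z,y)$ for points of $V\times W_2^\vee$. The affine functions on the fibers of $G\to X$ form a vector bundle $\mathcal{E}$ on $X$, which is an extension of $W_2\otimes\OO_X$ by $\OO_X$. The group $G$ is algebraic, and it is a Zariski open subset of the smooth projective variety $\overline G=\PP(\mathcal{E})$. Since $\mathcal{E}$ is an extension of trivial bundles, $\OO_{\overline G}(1)$ is nef and the $(w_2+1)$th power of its class vanishes.

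Let $\mathcal{L}$ be the tensor product of $\OO_{\overline G}(N)$ with the pullback of $\OO_X(9L\Theta)$. It is nef. Its sections are the holomorphic functions on $V\times W_2^\vee$ which are polynomials of degree at most $N$ in $y$ and have the factor of automorphy of $\sigma(z)^{9L}$. We have
\begin{equation}\label{degG}
\mathcal{L}^{\dim G}=\binom{g+w_2}{g}N^{w_2}(9L)^gg!\le\kappa N^{w_1}.
\end{equation}

\begin{lemma}\label{subgroup}
Let $H$ be a connected algebraic subgroup of $G$, with closure $\overline H$ in $\overline G$ and image $Y$ in $X$. Let $\nu$ be the dimension of the vector space $H\cap W_2^\vee$. Then
\[
\mathcal{L}^{\dim H}\cdot\overline H\ge N^\nu\deg Y\qquad\text{and}\qquad\nu\ge w_2-\dim(W_2\cap\Lie Y^\perp).
\]
\end{lemma}

\begin{proof}
The fibers of $\overline H\to Y$ are linear spaces of dimension $\nu$. Hence $\OO_{\overline G}(1)^\nu\cdot\Theta^{\dim Y}\cdot\overline H=\deg Y$, and the first inequality follows by nefness.

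Let $\delta\in W_2$ be annihilated by $H\cap W_2^\vee$. The linear form $(z,y)\mapsto y(\delta)$ on $\Lie H$ factors through a $\CC$-linear form $\phi$ on $\Lie Y$. For $\gamma\in\Omega\cap\Lie Y$, choose $y$ with $(\gamma,y)\in\Lie H$. The image of this vector in $G$ is $y+\ell_\gamma|_{W_2}\in H\cap W_2^\vee$, so that $\ell_\gamma(\delta)=-\phi(\gamma)$. These $\gamma$ span $\Lie Y$ over $\RR$. By (\ref{automorphy}), the antilinear form $\mathsf{h}(\,\cdot\,,\delta)$ is therefore $\CC$-linear on $\Lie Y$, hence zero there. Thus the annihilator of $H\cap W_2^\vee$, of dimension $w_2-\nu$, is contained in $\Lie Y^\perp$.
\end{proof}

\begin{lemma}\label{multbezout}
Let $H\ne G$ be a connected algebraic subgroup, $W$ be a subspace of $\Lie G$, and $s=\dim W-\dim(W\cap\Lie H)$. Let $\Sigma\subset H^0(\overline G,\mathcal{L})$ be a subspace whose base locus in $G$ has $H$ as an irreducible component. If every element of $\Sigma$ has order greater than $T$ along $W$ at every point of $H$, then
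\[
\binom{T+s}{s}\,\mathcal{L}^{\dim H}\cdot\overline H\le\mathcal{L}^{\dim G}.
\]
\end{lemma}

\begin{proof}
Intersect $\overline G$ successively with $\dim G-\dim H$ general elements of $\Sigma$, keeping at each step only the components containing $H$. These intersections are proper, since $H$ is a component of the base locus. As $\mathcal{L}$ is nef, the $\mathcal{L}$-degree does not increase. We end with $\overline H$ counted with multiplicity the length of $\OO_{G,H}/I$, where $I$ is generated by the chosen sections in the regular local ring $\OO_{G,H}$.

Choose $\delta_1,\ldots,\delta_s\in W$ independent modulo $\Lie H$. The ring homomorphism
\[
\OO_{G,H}\longrightarrow\CC(H)[t_1,\ldots,t_s]/(t_1,\ldots,t_s)^{T+1},\qquad f\longmapsto\sum_{|\alpha|\le T}(\delta^\alpha f)|_H\,\frac{t^\alpha}{\alpha!},
\]
is surjective on residue fields and on cotangent spaces, hence surjective. It kills $I$, and its target has length $\binom{T+s}{s}$.
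\end{proof}

\subsection{Proof of Theorem \ref{zero}}

For $y\in W_2^\vee$, let $P_j^y$ be the operator obtained from $P_j$ by replacing each $\delta\in W_2$ with $\delta+3Ly(\delta)$. Put
\[
\Phi(z,y)=\sum_jP_j^y(f_j\sigma^{3L})(z).
\]
This function is holomorphic, and polynomial of degree at most $N$ in $y$. It is nonzero, as one sees by taking the $f_j$ linearly independent and considering its part of highest degree in $y$. By (\ref{automorphy}),
\[
\Phi(z+\gamma,y-\ell_\gamma|_{W_2})=e^{3L(\ell_\gamma(z)+c_\gamma)}\Phi(z,y).
\]
Consequently, for every $x'=(z',y')$ and every $a\in V$, the function
\[
\Psi_{x',a}(x)=\Phi(x+x')\,\sigma(z+a)^{3L}\sigma(z-z'-a)^{3L}
\]
is a section of $\mathcal{L}$, and so are its derivatives with respect to $x'$. For given $x$ and $x'$, the last two factors are nonzero for a general $a$.

Put $W=W_1\times0\subset\Lie G$ and $T=2g\kappa N$. Let $Z_j\subset G$ be the set of points at which $\Phi$ has order greater than $jT$ along $W$. It is Zariski closed, being cut out by derivatives of the $\Psi_{x',a}$ at $x'=0$.

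Suppose that the theorem fails. Then
\[
G\ne Z_0\supset Z_1\supset\cdots\supset Z_{2g}\ni0.
\]
As $\dim G\le2g$, there is $j<2g$ with $\dim Z_j=\dim Z_{j+1}$. Let $Z'$ be an irreducible component of $Z_{j+1}$ of this dimension, and let $H\ne G$ be the identity component of its stabilizer. The set
\[
\{x\in G\mid x+Z'\subset Z_j\}
\]
is a finite union of cosets of $H$, one of which is $H$, because $Z_j$ has finitely many components. It is the base locus in $G$ of the space $\Sigma$ spanned by the derivatives of $\Psi_{x',a}$ with respect to $x'$, along $W$ and of order at most $jT$, where $a\in V$ and $x'$ lies over $Z'$. Since $H+Z'\subset Z_{j+1}$, Leibniz's formula shows that every element of $\Sigma$ has order greater than $T$ along $W$ at every point of $H$.

With the notations of Lemmas \ref{subgroup} and \ref{multbezout}, we have $s\le g$, so that $\binom{T+s}{s}\ge(2\kappa N)^s$. These lemmas and (\ref{degG}) give
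\begin{equation}\label{obstruction}
(2\kappa N)^sN^\nu\deg Y\le\kappa N^{w_1}.
\end{equation}
In particular $\deg Y\le\kappa N^g$. Note also that $s\ge w_1-\dim(W_1\cap\Lie Y)$.

If $Y=X$, then $\nu=w_2$ by Lemma \ref{subgroup}, and $H=G$, which is excluded. If $Y=0$, then $s=w_1$. In the remaining case, nondegeneracy and Lemma \ref{subgroup} give
\[
s>\dim(W_2\cap\Lie Y^\perp)\ge w_2-\nu,
\]
so that $s+\nu\ge w_2+1\ge w_1$. Thus we always have $s\ge1$ and $s+\nu\ge w_1$, which contradicts (\ref{obstruction}). \qed

\section{Hankel matrices and transcendence degree}\label{sechankel}

In this section we prove Theorem \ref{main}. We fix $q\in\DD_g$, and $q$-orthogonal subspaces $V_1,V_2$ satisfying (\ref{dims}). The other hypotheses of the theorem are used only in \ref{endproof}. Constants may depend on all the fixed data, but not on $N$, $L$, or $U$.

Let $W_1\subset\Lie X_q$ be the annihilator of $V_2$, and $W_2$ be the annihilator of $V_1$. Their dimensions are
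\[
w_1=g-d_2,\qquad w_2=g-d_1.
\]
We fix bases $\delta_1,\ldots,\delta_{w_1}$ of $W_1$ and $\delta'_1,\ldots,\delta'_{w_2}$ of $W_2$ consisting of integral linear combinations of the $\partial_k$. From now on, $\sigma$ is the series (\ref{defsigma}).

\subsection{Models}\label{models}

Let $\Bbbk$ be an algebraically closed subfield of $\CC_p$ containing $\QQ(\varphi_g(q))$. As $B_g$ is a fine moduli space \cite{fonseca16}, the variety $X_q$, its polarization, and the basis $(\omega,\eta)$ have a model over $\Bbbk$.

\begin{lemma}
The divisor $\Theta_q$ and the functions $\wp_{kl}$ are defined over $\Bbbk$.
\end{lemma}

\begin{proof}
The symmetric effective divisors defining the polarization are the translates of any one of them by the points of order dividing two. One of them is defined over $\Bbbk$, hence all are. Let $\iota$ be an automorphism of $\CC_p$ over $\Bbbk$. The function $\iota(\wp_{kl})-\wp_{kl}$ is regular, so it is a constant $b_{kl}$. In cohomology we have $\sum_lb_{kl}\omega_l=\iota(\eta_k)-\eta_k=0$. Hence $b_{kl}=0$.
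\end{proof}

As $3\Theta_q$ is very ample, there are sections $f_1,\ldots,f_g$ of $\OO_{X_q}(3\Theta_q)$, defined over $\Bbbk$, with $\det(\partial_kf_l(0))\ne0$. Complete them to a finite set of generators of the $\Bbbk$-algebra of regular functions on the affine variety $X_q\smallsetminus\Theta_q$, and adjoin the series $\sigma$ and $\partial_k\log\sigma$. The resulting series generate a $\Bbbk$-algebra stable under the $\partial_k$. Their constant terms lie in $\Bbbk$, since $\sigma$ is even and $\sigma(0)=1$. After adjoining finitely many constants from $\Bbbk$, we obtain series $\psi_1,\ldots,\psi_s$, including $f_1,\ldots,f_g$ and $\sigma$, such that
\begin{equation}\label{system}
\partial_k\psi_j\in\ZZ[\psi_1,\ldots,\psi_s],\qquad\psi_j(0)\in\Bbbk.
\end{equation}

By a \emph{model} we mean a finitely generated $\QQ$-subalgebra $R$ of $\Bbbk$, containing the $\psi_j(0)$ and $\det(\partial_kf_l(0))^{-1}$, together with a descent of $X_q$ to an abelian scheme over $R$, to which $\Theta_q$, the basis $\partial_k$, and the functions $\wp_{kl}$ and $f_l$ extend with their defining properties. Models exist by spreading out. Fix one, and write
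\[
R=\QQ[\xi_1,\ldots,\xi_r],\qquad Z=\Spec R\subset\AA^r_{\QQ},
\]
where $\xi\in\OO^r$, and each $\psi_j(0)$ is one of the $\xi_i$ divided by a power of $p$. Then $Z$ is the Zariski closure of $\xi$, and $\dim Z\le\trdeg_{\QQ}\Bbbk$.

We denote specialization at $y\in Z(\CC_p)$ by a subscript. The series $\sigma$ lies in $R[[z]]$, and $\sigma_y$ is a formal theta function for $(X_y,\Theta_y)$. The functions $f_{1,y},\ldots,f_{g,y}$ are algebraically independent. The subspaces $W_{1,y}$ and $W_{2,y}$ of $\Lie X_y$ are spanned by the $\delta_{i,y}$ and the $\delta'_{i,y}$ respectively.

\begin{prop}\label{core}
Assume that, for every sufficiently large $N$ and every $y\in Z(\CC_p)$ with $y\equiv\xi\bmod p^N$, the pair $(W_{1,y},W_{2,y})$ is nondegenerate up to degree $\kappa N^g$. Then $\dim Z\ge g/c$.
\end{prop}

\subsection{Auxiliary lemmas}

For integers $N\ge2$ and $1\le L\le N$, consider the matrix with entries in $R$
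\[
\mathsf{M}=\Big(\delta^\alpha\delta'^\beta(f^\mu\sigma^{3L})(0)\Big)_{\alpha,\,(\beta,\mu)}.
\]
Its rows are indexed by the multi-indices $\alpha$ with $|\alpha|\le4g^2\kappa N$, and its columns by the pairs $(\beta,\mu)$ with $|\beta|\le N$ and $|\mu|\le L$. Here $f^\mu=f_1^{\mu_1}\cdots f_g^{\mu_g}$.

\begin{lemma}\label{arith}
There is an integer $C$ such that every entry of $p^{CN}\mathsf{M}$ is the value at $\xi$ of a polynomial in $\ZZ[x_1,\ldots,x_r]$ of degree $O(N)$ and length $N^{O(N)}$.
\end{lemma}

\begin{proof}
By (\ref{system}), the $\delta_i$ and $\delta_i'$ lift to derivations of a polynomial ring over $\ZZ$ in $s$ variables. Applied to a polynomial of degree $d$, such a derivation increases the degree by $O(1)$ and multiplies the length by $O(d)$. We apply $O(N)$ of them to a monomial of degree at most $4N$. It remains to substitute the $\psi_j(0)$ and to clear the powers of $p$.
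\end{proof}

The next lemma is the only place where the orthogonality of $V_1$ and $V_2$ is used.

\begin{lemma}\label{lowrank}
There is an integer $C$ such that, for every integer $U\ge1$, the matrix $p^{CL}\mathsf{M}$ is congruent modulo $p^U$ to a matrix with entries in $\OO$ whose rank over $\CC_p$ is
\[
O\big(L^{d_1}(LU)^{c/2}\big).
\]
\end{lemma}

\begin{proof}
The series $f^\mu\sigma^{3L}$ is the expansion at $u=1$ of a holomorphic function $\sum_na_{\mu,n}u^n$ on the torus, which has the same functional equation as $\theta^{3L}$ under translation by $q^m$. By (\ref{funceq}),
\begin{equation}\label{fourier}
a_{\mu,n+3Lm}=a_{\mu,n}\,q(n,m)\,Q(m)^{3L}\qquad(m,n\in\ZZ^g).
\end{equation}
Let $\|\cdot\|$ be the Euclidean norm. For $L=1$ there are $g+1$ functions, and (\ref{fourier}) gives $v(a_{\mu,n})\ge\|n\|^2/C-C$ for some integer $C\ge1$. In general, $f^\mu\sigma^{3L}$ is a product of $L$ of these functions. By the Cauchy--Schwarz inequality,
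\begin{equation}\label{decay}
v(p^{CL}a_{\mu,n})\ge\frac{\|n\|^2}{CL}.
\end{equation}

Write $\delta(n)^\alpha=\prod_i\delta_i(n)^{\alpha_i}\in\ZZ$, and similarly for $\delta'$. The column of $\mathsf{M}$ of index $(\beta,\mu)$ is
\begin{equation}\label{column}
\Big(\sum_{n\in\ZZ^g}a_{\mu,n}\,\delta'(n)^\beta\,\delta(n)^\alpha\Big)_\alpha.
\end{equation}
Choose subgroups $\Lambda_1,\Lambda_2$ of $\ZZ^g$ spanning $V_1,V_2$, with $q(\Lambda_1,\Lambda_2)=1$. The forms $\delta'_i$ vanish on $\Lambda_1$. Hence, by (\ref{fourier}), the contribution of a coset $n+3L\Lambda_1$ to (\ref{column}) is $a_{\mu,n}\delta'(n)^\beta\,\mathbf{t}_n$, where
\[
\mathbf{t}_n=\Big(\sum_{m\in\Lambda_1}q(n,m)\,Q(m)^{3L}\,\delta(n+3Lm)^\alpha\Big)_\alpha.
\]
This vector does not depend on $(\beta,\mu)$. For $m\in\Lambda_1$, a shift of the summation index gives $\mathbf{t}_{n+3Lm}=q(n,m)^{-1}Q(m)^{-3L}\,\mathbf{t}_n$. For $m\in\Lambda_2$ we have $\mathbf{t}_{n+m}=\mathbf{t}_n$, since $q(\Lambda_1,\Lambda_2)=1$ and the $\delta_i$ vanish on $\Lambda_2$. Thus the span of $\mathbf{t}_n$ depends only on the class of $n$ modulo $3L\Lambda_1+\Lambda_2$.

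Now keep in (\ref{column}) only those cosets of $3L\Lambda_1$ which meet the ball $\|n\|^2\le CLU$, and multiply by $p^{CL}$. By (\ref{decay}), we obtain a matrix with entries in $\OO$, congruent to $p^{CL}\mathsf{M}$ modulo $p^U$. Its rank is at most the number of classes modulo $3L\Lambda_1+\Lambda_2$ which meet the ball. As $\ZZ^g/(\Lambda_1+\Lambda_2)$ has rank $c$, the ball meets $O((LU)^{c/2})$ classes modulo $\Lambda_1+\Lambda_2$. Each of them consists of $(3L)^{d_1}$ classes modulo $3L\Lambda_1+\Lambda_2$.
\end{proof}

\subsection{Proof of Proposition \ref{core}}

Put $t=\dim Z$ and $e=d_1-d_2=w_1-w_2\in\{0,1\}$. Let $N$ be large and take $L=\lfloor N^{e/g}\rfloor$. The number of columns of $\mathsf{M}$ is
\[
n=\binom{N+w_2}{w_2}\binom{L+g}{g}\asymp N^{w_2}L^g,
\]
and the number of rows is $O(N^g)$.

By Lemmas \ref{arith} and \ref{lowrank}, a nonzero integer multiple of $\mathsf{M}$ can be written as $\mathsf{P}(\xi)$, for a matrix $\mathsf{P}$ over $\ZZ[x]$ with the following two properties. Its entries have degree $O(N)$ and length $N^{O(N)}$. Moreover, $\mathsf{P}(\xi)$ is congruent modulo $p^U$ to a matrix $\mathsf{P}_0$ over $\OO$ of rank at most $n/2$, for some integer $U$ with
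\begin{equation}\label{lowerU}
U\gg\frac{(n/L^{d_1})^{2/c}}{L}\gg\frac{(NL)^{2w_2/c}}{L}.
\end{equation}

Let $\mathcal{F}$ be the family of $n\times n$ minors of $\mathsf{P}$. There are $N^{O(n)}$ of them. Their degrees are $O(nN)$, and the sum of their lengths is $N^{O(nN)}$. Let us check the two conditions of Theorem \ref{criterion}, with $S=\lceil n/2\rceil$ and $m=N$.

The entries of $\mathsf{P}-\mathsf{P}_0$ lie in the ideal $(x-\xi,p^U)$ of $\OO[x]$. Expand a minor of $\mathsf{P}_0+(\mathsf{P}-\mathsf{P}_0)$ by multilinearity in the columns. The terms with more than $n/2$ columns from $\mathsf{P}_0$ vanish, and the others lie in $(x-\xi,p^U)^S$. This is condition (1).

Let $y\in Z(\CC_p)$ be congruent to $\xi$ modulo $p^N$. The $f_y^\mu$, for $|\mu|\le L$, are linearly independent sections of $\OO_{X_y}(3L\Theta_y)$, and $L^gN^{w_2}\le N^{w_1}$. By Theorem \ref{zero}, the columns of $\mathsf{M}_y$ are linearly independent. Hence so are those of $\mathsf{P}(y)$. This is condition (2).

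Theorem \ref{criterion} now gives $U\ll N^{t+1}\log N$. We compare with (\ref{lowerU}) and let $N$ tend to infinity. Since $2w_2=g+c-e$, we find
\[
t+1\ge\Big(1+\frac eg\Big)\frac{g+c-e}{c}-\frac eg=1+\frac{g^2-e^2}{gc}.
\]
If $e=0$, then $ct\ge g$. If $e=1$, then $g\ge2$ and the integer $ct$ is at least $g-1/g$, so again $ct\ge g$. \qed

\subsection{Proof of Theorem \ref{main}}\label{endproof}

Take for $\Bbbk$ the algebraic closure of $\QQ(\varphi_g(q))$ in $\CC_p$, and fix a model. It is enough to verify the hypothesis of Proposition \ref{core}. We first describe the fibers near $\xi$.

\begin{lemma}\label{nearby}
There is an integer $N_0$ with the following property. If $N>N_0$ and $y\in Z(\CC_p)$ is congruent to $\xi$ modulo $p^N$, then there are $q_y\in\DD_g$ and an isomorphism of principally polarized abelian varieties $X_y\cong X_{q_y}$ such that, modulo $p^{N-N_0}$, the ratios $(q_y)_{kl}/q_{kl}$ are congruent to $1$, and the matrix of the $\partial_{k,y}$ in the basis $u_l\,\partial/\partial u_l$ is congruent to the identity.
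\end{lemma}

\begin{proof}
The varieties $X_{\tilde q}$, for $\tilde q$ in a small polydisc around $q$, form a rigid analytic family of principally polarized abelian varieties. Choose a level $3$ structure on it. The resulting map to the fine moduli space $A_{g,3}$ is \'etale at $q$. Indeed, the Kodaira--Spencer map of this family identifies the symmetric products of the $\omega_k$ with the forms $dq_{kl}/q_{kl}$ (\cite{FC90} III.9). By the inverse function theorem, the map is an isomorphism near $q$.

The level structure on $X_\xi=X_q$ extends over an analytic neighborhood of $\xi$ in $Z$. After shrinking this neighborhood, the family $X_y$ is therefore the pullback of the family $X_{\tilde q}$ by an analytic map $y\mapsto q_y$, through an isomorphism which is the identity at $\xi$. The ratios and the matrix in the statement are analytic functions of $y$, with values $1$ and the identity at $\xi$. Analytic functions are Lipschitz on a small ball around $\xi$.
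\end{proof}

Let $N$ be large, let $y\equiv\xi\bmod p^N$, and identify $X_y$ with $X_{q_y}$. Let $Y\ne0,X_y$ be an abelian subvariety of degree at most $\kappa N^g$. Take $d$ and $\varepsilon$ as in \ref{normend}, and let $M$ be the integral matrix of $\varepsilon$. Then
\[
M^2=dM,\qquad q_y(m,Mn)=q_y(Mm,n)\qquad(m,n\in\ZZ^g).
\]
The matrices $q_y$ and $q$ have the same valuations. Hence $M/d$ is an orthogonal projector for the fixed positive-definite form $v\circ q$, and the entries of $M$ are $O(N^g)$.

For $m,n$ in the standard basis, $q(m,Mn)/q(Mm,n)$ is thus a monomial in the $q_{kl}$ with exponents $O(N^g)$, and it is congruent to $1$ modulo $p^{N-N_0}$. As $q$ is Diophantine and $N$ is large, it equals $1$. It follows that the image $E$ and the kernel $E'$ of $M$ in $\QQ^g$ form a splitting of $q$.

Identify $\Lie X_{q_y}$ with $\Lie X_q$ by means of the bases $u_l\,\partial/\partial u_l$. Then $\Lie Y$ is the annihilator of $E'$, and $\Lie Y^\perp$ is the annihilator of $E$. By (\ref{stable}),
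\begin{align*}
&\dim(W_1\cap\Lie Y)+\dim(W_2\cap\Lie Y^\perp)\\
&\qquad=2g-\dim(V_2+E')-\dim(V_1+E)\\
&\qquad=c+\dim(V_1\cap E)+\dim(V_2\cap E')<c+d_1=w_1.
\end{align*}

It remains to replace $W_i$ by $W_{i,y}$. The two intersections above are the kernels of $d-\varepsilon$ on $W_1$ and of $\varepsilon$ on $W_2$. In the chosen bases, these maps have integral matrices with entries $O(N^g)$, so their nonzero minors have valuation $O(\log N)$. By Lemma \ref{nearby}, the corresponding matrices for $W_{1,y}$ and $W_{2,y}$ are congruent to them modulo $p^{N-N_0}$. For large $N$, their ranks are therefore at least as large, and their kernels are no larger. Thus $(W_{1,y},W_{2,y})$ is nondegenerate up to degree $\kappa N^g$. \qed

\section{Values of Eisenstein series and of $\varphi_g$}

We now deduce the inequalities (\ref{introA}) and (\ref{introB}). All our applications have $c=1$.

\begin{theorem}\label{ranktwo}
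Let $q\in\DD_g$. Assume that the entries of $q$ generate a group of rank at most two, and that $X_q$ is isogenous to a product of pairwise non-isogenous simple abelian varieties. Then $\trdeg_{\QQ}\QQ(\varphi_g(q))\ge g$.
\end{theorem}

\begin{coro}\label{eisenstein}
Let $q_1,\ldots,q_n\in\CC_p$, with $0<|q_j|<1$, be pairwise multiplicatively independent, and assume that they generate a group of rank at most two. Then at least $n$ of the numbers
\[
E_2(q_j),\quad E_4(q_j),\quad E_6(q_j)\qquad(1\le j\le n)
\]
are algebraically independent over $\QQ$.
\end{coro}

In particular, the values of $E_2$, $E_4$, $E_6$ at the nonzero integers divisible by $p$ generate a subfield of $\QQ_p$ of infinite transcendence degree.

\begin{theorem}\label{minor}
Let $g\ge2$, let $q\in\DD_g$ be such that $X_q$ is simple, and put $q'=(q_{kl})_{1\le k,l\le g-1}$. Assume that $q$ is Diophantine, for instance with algebraic entries, or that $X_q$ is definable over $\overline{\QQ}$. Then
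\[
\trdeg_{\QQ}\QQ(\varphi_g(q),\varphi_{g-1}(q'))\ge2g-1.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{ranktwo} and of Corollary \ref{eisenstein}}

\begin{proof}[Proof of Theorem \ref{ranktwo}]
The matrix $q$ is Diophantine by Lemma \ref{dioph}. Let $\Gamma$ be the group generated by its entries, and choose a homomorphism $v':\Gamma\to\QQ$ such that $(v,v')$ has finite kernel. Two subspaces of $\QQ^g$ are $q$-orthogonal if and only if they are orthogonal for both bilinear forms $b=v\circ q$ and $b'=v'\circ q$. Write $b'(m,n)=b(Jm,n)$. The operator $J$ is self-adjoint for the definite form $b$, hence semisimple. Both members of any splitting are $J$-stable.

If a rational matrix commutes with $J$, its adjoint for $b$ is also an adjoint for $b'$. By \ref{degenerate}, some nonzero multiple of it defines an endomorphism of $X_q$. By hypothesis, $\End(X_q)\otimes\QQ$ is a product of division algebras. Hence no nonzero nilpotent matrix commutes with $J$, and the characteristic polynomial $\chi$ of $J$ is squarefree. We may thus identify $\QQ^g$ with $\QQ[T]/(\chi)$, in such a way that $J$ is multiplication by $T$.

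Let $\phi$ be the linear form on this algebra giving the coefficient of $T^{g-1}$ in the representative of degree less than $g$. The pairing $\phi(mn)$ is perfect. Since $b(m,n)=b(1,mn)$ is perfect as well, there is a unit $a$ with $b(m,n)=\phi(amn)$. Put $d_1=\lfloor g/2\rfloor$, $d_2=g-1-d_1$, and
\[
V_1=\{m\mid\deg m<d_1\},\qquad V_2=a^{-1}\{n\mid\deg n<d_2\}.
\]
For $m\in V_1$ and $n\in V_2$, both $amn$ and $Tamn$ are represented by polynomials of degree at most $g-2$. Hence $V_1$ and $V_2$ are $q$-orthogonal, and (\ref{dims}) holds with $c=1$.

Let $(E,E')$ be a splitting, and put $j=\dim E$. Then $1\le j\le g-1$, and in particular $d_1\ge1$. The subspaces $E$ and $E'$ are the ideals generated by divisors of $\chi$ of degrees $g-j$ and $j$. Therefore
\[
\dim(V_1\cap E)=\max(0,d_1-g+j),\qquad\dim(V_2\cap E')=\max(0,d_2-j).
\]
Each of these is less than $d_1$, and at most one is nonzero, because $d_1+d_2<g$. Thus (\ref{stable}) holds, and Theorem \ref{main} applies.
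\end{proof}

\begin{proof}[Proof of Corollary \ref{eisenstein}]
Two Tate curves are isogenous if and only if their parameters are multiplicatively dependent. We may thus apply Theorem \ref{ranktwo} to $q_1\oplus\cdots\oplus q_n$, and conclude by (\ref{product}) and (\ref{eisfield}).
\end{proof}

\subsection{Proof of Theorem \ref{minor}}

Regard $\QQ^{g-1}$ as the span of the first $g-1$ basis vectors of $\QQ^g$. Consider $q\oplus q'\in\DD_{2g-1}$, and the subspaces
\[
V_1=\{(m,m)\mid m\in\QQ^{g-1}\},\qquad V_2=\{(n,-n)\mid n\in\QQ^{g-1}\}
\]
of $\QQ^g\oplus\QQ^{g-1}$. They are orthogonal for $q\oplus q'$, since $q(m,n)q'(m,-n)=1$, and (\ref{dims}) holds with $c=1$. As $X_q$ is simple and $\dim X_{q'}<g$, there is no nonzero homomorphism between $X_q$ and $X_{q'}$, in either direction.

Assume first that $q$ is Diophantine. Then so is $q\oplus q'$. The projector of a splitting is block diagonal, and its first block is $0$ or $1$. Hence one member of the splitting is $\QQ^g\oplus E_0$, with $E_0\ne\QQ^{g-1}$, and the other is contained in $0\oplus\QQ^{g-1}$. The left-hand side of (\ref{stable}) equals $\dim E_0<g-1$. The result follows from Theorem \ref{main} and (\ref{product}).

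Assume now that $X_q$ is definable over $\overline{\QQ}$. Let $\Bbbk$ be the algebraic closure of $\QQ(\varphi_g(q),\varphi_{g-1}(q'))$ in $\CC_p$. We can choose a model for $q\oplus q'$, in the sense of \ref{models}, which respects the product decomposition, and whose first factor is the base change of an abelian variety over a number field contained in $R$. For every $y\in Z(\CC_p)$, we then have $X_y=X_y'\times X_y''$, where $X_y'$ is simple of dimension $g$ and $X_y''$ has dimension $g-1$. Moreover, $W_{1,y}$ and $W_{2,y}$ are graphs of surjective linear maps $\Lie X_y'\to\Lie X_y''$.

Let $Y\ne0,X_y$ be an abelian subvariety. One of $Y$ and $Y^\perp$ is $X_y'\times Y_0$, with $Y_0\ne X_y''$, and the other is contained in $0\times X_y''$. Hence
\[
\dim(W_{1,y}\cap\Lie Y)+\dim(W_{2,y}\cap\Lie Y^\perp)=1+\dim Y_0<g=w_1.
\]
Thus $(W_{1,y},W_{2,y})$ is nondegenerate up to any degree, and Proposition \ref{core} gives $\trdeg_{\QQ}\Bbbk\ge2g-1$. \qed

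\subsection{Further examples}

\begin{ex}
Let $\alpha$ be a totally real algebraic integer of degree $g$. Let $x,y\in\CC_p^\times$ be multiplicatively independent, with $v(x)+v(y)\alpha$ totally positive. The pairing
\[
q(m,n)=x^{\Tr(mn)}y^{\Tr(\alpha mn)}
\]
on $\ZZ[\alpha]$ defines an abelian variety $X_q$ with endomorphism algebra $\QQ(\alpha)$. By Theorem \ref{ranktwo}, we have $\trdeg_{\QQ}\QQ(\varphi_g(q))\ge g$.
\end{ex}

\begin{ex}
Let $q\in\DD_g$ be tridiagonal, that is, $q_{kl}=1$ for $|k-l|\ge2$. Assume that the $2g-1$ entries $q_{kk}$ and $q_{k,k+1}$ are multiplicatively independent algebraic numbers. The projector of a splitting would be self-adjoint for each of the forms $m_kn_k$ and $m_kn_{k+1}+m_{k+1}n_k$, hence scalar. So there is no splitting. Let $V_1$ be spanned by the first $\lfloor g/2\rfloor$ basis vectors, and $V_2$ by the last $g-1-\lfloor g/2\rfloor$. Theorem \ref{main} gives $\trdeg_{\QQ}\QQ(\varphi_g(q))\ge g$.
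\end{ex}

\begin{ex}
Let $q,\tilde q\in\DD_g$ have algebraic entries and differ only in the last diagonal entry. Assume that $X_q$ and $X_{\tilde q}$ are simple and not isogenous. The only splittings of $q\oplus\tilde q$ are given by its two blocks. Theorem \ref{main}, with $V_1=\{(m,m)\mid m\in\QQ^g\}$ and $V_2=\{(n,-n)\mid n\in\QQ^{g-1}\}$, gives
\[
\trdeg_{\QQ}\QQ(\varphi_g(q),\varphi_g(\tilde q))\ge2g.
\]
Hence at least one of $\varphi_g(q)$ and $\varphi_g(\tilde q)$ generates a field of transcendence degree at least $g$.
\end{ex}

\end{document}
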